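\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbf{F}}
\newcommand\N{\mathbf{N}}
\newcommand\Z{\mathbf{Z}}
\newcommand\R{\mathbf{R}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Bases with $(c+o(1))\log n$ representations]{Additive bases with asymptotically logarithmic representation functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $c>0$ we construct a set $A$ of natural numbers such that $n$ has $(c+o(1))\log n$ representations as a sum of two elements of $A$ as $n \to \infty$, with no exceptional set of $n$. This answers a question of Erd\H{o}s, who expected that no such set exists. The classical random construction gives an asymptotic formula only when the number of representations grows faster than $\log n$. Following an idea from Tao's construction of Nikodym sets, we select quadratic varieties at random instead of individual points. The main new ingredient is a colouring of a union of parabolae in $\F_p^2$ that uses very few colours, yet distinguishes the two roots of most of the quadratic equations that arise.
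\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a subset of an abelian group. A \emph{representation} of an element $z$ in $X$ is an ordered pair $(x,y) \in X \times X$ with $x+y=z$, and we write
$$ r_X(z) \coloneqq |\{ (x,y) \in X \times X: x+y=z \}|.$$
A set $A \subset \N = \{0,1,2,\dots\}$ is an \emph{additive basis} if $r_A(n) > 0$ for all large $n$. Erd\H{o}s \cite{erdos} asked whether there is a set $A \subset \N$ for which
\begin{equation}\label{question}
\lim_{n \to \infty} \frac{r_A(n)}{\log n} \quad \hbox{exists and is finite and non-zero.}
\end{equation}
He believed that there is not, and later offered \$500 for a solution; the question is Problem 66 in \cite{bloom}. The relevant earlier results are as follows.

\begin{itemize}
\item Erd\H{o}s \cite{erdos} showed that a suitable random set obeys $r_A(n) \asymp \log n$ for all large $n$. This construction gives \eqref{question} if one may ignore a set of $n$ of density zero. See \cite{dubickas} for explicit constants, and \cite{tetali}, \cite{tafula} for sums of more than two terms.
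\item For sufficiently regular $F$ with $F(n)/\log n \to \infty$, Erd\H{o}s and S\'ark\"ozy \cite{es2} obtained random sets with
\begin{equation}\label{es-upper}
r_A(n) = F(n) + O\left(\sqrt{F(n) \log n}\right).
\end{equation}
An error term of this size is as large as the main term when $F(n) \asymp \log n$.
\item In the opposite direction, they showed \cite{es1} that $r_A(n) = \log n + o(\sqrt{\log n})$ is impossible. Horv\'ath \cite{horvath} strengthened this by excluding the bound $|r_A(n) - \log n| \leq (1-\eps)\sqrt{\log n}$ for all large $n$.
\item In finite groups, algebraic sets do better than random ones. Ruzsa \cite{ruzsa} used three parabolae to build a basis of $\F_p^2$ with boundedly many representations, and from it a basis of $\N$ whose representation function is bounded in mean square. Cilleruelo, Ruzsa and Vinuesa \cite{crv} showed that for a suitable union of $k$ parabolae the number of representations is $k^2 + O(k^{3/2})$.
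\item Jain, Pham, Sawhney and Zakharov \cite{jpsz} used Ruzsa's sets as the permitted digits in a mixed radix expansion, obtaining an explicit basis with $r_A(n) = n^{o(1)}$.
\end{itemize}

We answer Erd\H{o}s's question in the affirmative.

\begin{theorem}[Logarithmic representation functions]\label{main}
For every $c>0$ there is a set $A \subset \N$ such that $r_A(n) = (c+o(1)) \log n$ as $n \to \infty$.
\end{theorem}

Our starting point is Tao's work on Nikodym sets \cite{tao}. There, as here, independent random points run into a logarithmic threshold that comes from combining a Poisson law with a union bound. Tao improves on the threshold by using random quadratic varieties, whose incidences are decided by the quadratic character of a discriminant. We likewise take $A$ to be a random union of pieces of products of parabolae. We also meet a version of the main obstacle in \cite{tao}: a quadratic equation with one root almost always has a second. Our second theorem deals with this obstacle.

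Suppose that the elements of $X$ have been coloured. The \emph{colour pair} of a representation $(x,y)$ is the ordered pair formed by the colours of $x$ and $y$. A representation of $z$ is \emph{twinned} if some other representation of $z$ has the same colour pair.

\begin{theorem}[Coloured modular bases]\label{modular}
For every $0 < \eta < 1$ there is an $M \geq 1$ with the following property. Let $w \geq M$ be even and let $Q = 2^w$. Then there is a set $X \subset \Z/Q\Z$, with $\mu \coloneqq |X|^2/Q$ lying in $[1,M]$, and a colouring of $X$ from a palette of $K \geq 2$ colours, such that:
\begin{itemize}
\item[(i)] $|r_X(z) - \mu| \leq \eta \mu$ for every $z \in \Z/Q\Z$;
\item[(ii)] every $z$ has at most $\eta\mu$ twinned representations, and no three of its representations have the same colour pair;
\item[(iii)] $K^{\mu} \leq Q^\eta$.
\end{itemize}
\end{theorem}

We deduce Theorem \ref{main} from Theorem \ref{modular} in Section \ref{main-sec}, and prove Theorem \ref{modular} in Section \ref{2d-sec}.

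Several ingredients are borrowed. Part (i) of Theorem \ref{modular} is essentially the construction of \cite{crv}, and the use of modular bases as digits follows \cite{jpsz}. The colouring is related to the problem of avoiding symmetrically coloured progressions, introduced by Deng, Tidor and Zhao \cite{dtz}. The sum of norm forms in Lemma \ref{norm}, and the idea of combining it with colours that control carries, come from work of Shi and Dong \cite{shi} on that problem\footnote{This attribution is from memory. We prove everything that we use from it.}.

\subsection{Notation}

The statements $X \ll Y$, $Y \gg X$ and $X = O(Y)$ all mean that $|X| \leq CY$ for a constant $C$, and $X \asymp Y$ means that both $X \ll Y$ and $Y \ll X$. In Section \ref{main-sec} the implied constants may depend on $c$, and $o(1)$ refers to the limit $n \to \infty$. In Section \ref{2d-sec} they are absolute unless a subscript indicates otherwise.

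\section{The probabilistic method}\label{prob-sec}

We need two standard tail bounds. Select the elements of a finite set independently, with arbitrary probabilities, and let $\mathcal{S}$ be a family of non-empty subsets. Call a member of $\mathcal{S}$ selected if all its elements are. Let $N$ be the number of selected members, and let $N^*$ be the largest number of pairwise disjoint selected members.

For any real $x$ and any integer $1 \leq j < x$ we have
\begin{equation}\label{disjoint}
\P(N^* \geq x) \leq \left( \frac{\E N}{x-j} \right)^j
\end{equation}
(compare \cite{tetali}). Indeed, the expected number of ordered $j$-tuples of disjoint selected members is at most $(\E N)^j$, and there are at least $(x-j)^j$ such tuples when $N^* \geq x$. For the lower tail we use Janson's inequality \cite[Theorem 2.14]{jlr}: for $0 \leq t \leq \E N$,
\begin{equation}\label{janson}
\P(N \leq \E N - t) \leq \exp\left( - \frac{t^2}{2\Sigma} \right),
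\end{equation}
where $\Sigma$ is the expected number of ordered pairs of intersecting (possibly equal) selected members.

\subsection{Heuristic arguments}

This subsection only motivates the construction and is not used in the proofs.

Erd\H{o}s's set contains each large $a$ independently with probability $(c \log a/\pi a)^{1/2}$. Then $r_A(n)/2$ is nearly a Poisson variable of mean $\frac{c}{2}\log n$, so a relative deviation of size $\eps$ has probability about $n^{-c\eps^2/4}$. For small $\eps$ this is far too large for a union bound over $n$. It would suffice, however, if the $n$ in a dyadic range gave rise to only $n^{o(1)}$ \emph{distinct} random variables $r_A(n)$.

To arrange this, restrict most of the digits of $a$, in a very large base, to lie on unions of parabolae. Then let a single coin toss decide the membership of all those $a$ that use the same parabolae and agree in the unrestricted digits. Whether a digit of $n$ is a sum of points from two given parabolae depends only on the quadratic character of a discriminant. So $r_A(n)$ depends on little more than the unrestricted digits of $n$ and a short list of signs.

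The difficulty is that solutions come in pairs. With $t$ restricted digits, representations are selected in clumps of size $2^t$, which divides the exponent in the deviation probability by $2^t$. On the other hand, the unrestricted digits must make up a proportion of at least about $1/t$ of the expansion, so that new digits can be introduced as $n$ grows. The loss exceeds the gain.

We therefore break up the clumps by colouring the parabolae and tossing separate coins for separate colours. With $K$ colours and $\mu$ representations, a digit of $n$ can now produce about $K^{2\mu}$ lists of colour pairs, which is why we need Theorem \ref{modular}(iii). A random colouring will not do: it should leave all representations twinned for a proportion $K^{-O(\mu)}$ of the residues, whereas (ii) allows no exceptions. For $k$ parabolae, so that $\mu \approx k^2$, our algebraic colouring makes the proportion of badly twinned residues as small as $K^{-k^{9/4}}$. This gap between the exponents $2$ and $9/4$ reconciles (ii) with (iii).

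\section{Proof of the main theorem}\label{main-sec}

In this section we assume Theorem \ref{modular} and prove Theorem \ref{main}. Fix $c>0$. There are five steps.
\begin{enumerate}
\item We set up a mixed radix expansion in which each digit is short compared to its position, and attach a coloured modular basis to each digit.
\item We give each admissible integer a label, and form $A$ by selecting labels independently.
\item We estimate the expected number of representations of $n$, and show that clumps contribute little to it; see Proposition \ref{weights}.
\item We encode the representations of $n$ as a graph on the labels, and show that the main part of this graph takes only $n^{o(1)}$ values; see Proposition \ref{few}.
\item We apply the tail bounds, with a union bound over these graphs.
\end{enumerate}

\subsection{Step 1: Choice of digits}

For each integer $h \geq 1$ put $\eta(h) \coloneqq \exp(-4^{(h+1)^2})$, and let $M(h)$ be the constant that Theorem \ref{modular} provides for $\eta(h)$. We may take $M(h)$ to be non-decreasing.

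Let $s_0 \coloneqq 0$, let $s_1 = w_0$ be an even integer exceeding $M(1)$, and let $h_1 \coloneqq 1$. For $j \geq 1$ define
$$ w_j \coloneqq 2 \left\lceil \frac{s_j}{2h_j} \right\rceil, \qquad s_{j+1} \coloneqq s_j + w_j, \qquad h_{j+1} \in \{h_j, h_j+1\}.$$
However the $h_j$ are chosen, $s_j/h_j$ is non-decreasing, and hence so is $w_j$. Both $s_j$ and $w_j$ grow without bound as long as $h_j$ is held fixed. By waiting long enough before each increment, we can therefore arrange that $h_j \to \infty$, that $w_j \geq M(h_j)$ for all $j \geq 1$, and that for all large $i$ we have
\begin{equation}\label{slow}
h_{i-h_i^2-2} \geq h_i - 1 \qquad \hbox{and} \qquad (2M(h_i))^{2h_i^2} + \frac{1}{\eta(h_i)} \leq \log s_i.
\end{equation}

Put $Q_j \coloneqq 2^{w_j}$. Each positive integer $a$ has a unique expansion $a = \sum_{j \geq 0} a_j 2^{s_j}$ with \emph{digits} $0 \leq a_j < Q_j$. The \emph{height} $i(a)$ is the largest $j$ with $a_j \neq 0$. For $j \geq 1$, let $X_j$ be the coloured set given by Theorem \ref{modular} for $\eta(h_j)$ and $w_j$, with parameters $\mu_j$ and $K_j$. We regard $X_j$ as a set of digits. Define
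$$ J(i) \coloneqq \{ j \leq i-5 : s_j \geq 10 w_i \}.$$
This is an interval of positive integers. If $j \in J(i)$, then $(1+1/h_i)^{i-j} \leq s_i/s_j \leq h_i$, and so
\begin{equation}\label{J-size}
J(i) \subset [i-h_i^2, i-5].
\end{equation}

\subsection{Step 2: Construction of the random set}

Let $i_*$ be a large constant. The indices in $J(i(a))$ are called \emph{active} for $a$. We call $a$ \emph{admissible} if $i(a) \geq i_*$ and $a_j \in X_j$ for all active $j$. The \emph{label} $\lambda(a)$ of an admissible integer consists of
\begin{itemize}
\item its height $i(a)$;
\item the digit $a_j$, for each inactive $j$;
\item the colour of $a_j$, for each active $j$.
\end{itemize}
Let $\hat a$ be the result of replacing the active digits of $a$ by zero, so that $\hat a/a \to 1$ as $a \to \infty$. Set
$$ \rho(a) \coloneqq \left( \frac{c \log \hat a}{\pi \hat a} \right)^{1/2} \prod_{j \in J(i(a))} \frac{Q_j}{|X_j|}.$$
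This quantity depends only on $\lambda(a)$. Since $|X_j| \geq Q_j^{1/2}$ and $a \geq \prod_{j < i(a)} Q_j$, we have
\begin{equation}\label{rho}
\rho(a) \ll \left(\frac{\log a}{a}\right)^{1/2} \prod_{j \in J(i(a))} Q_j^{1/2} \leq (\log a)^{1/2} \prod_{j < i(a):\ j \notin J(i(a))} Q_j^{-1/2}.
\end{equation}
The last product includes the index $j=i(a)-1$, so $\rho(a) \leq 1$ once $i_*$ is large.

Select the labels independently, the label $\lambda(a)$ with probability $\rho(a)$, and let $A$ be the set of admissible integers whose label is selected. We will show that $A$ almost surely satisfies Theorem \ref{main}.

\subsection{Step 3: Weighted counts of representations}

Let $n$ be large, and abbreviate
$$ i \coloneqq i(n), \qquad h \coloneqq h_i, \qquad M \coloneqq M(h), \qquad \eta \coloneqq \eta(h-1) = \exp(-4^{h^2}).$$
For $i-10 \leq j \leq i$ we have $s_j = (1+o(1)) \log_2 n$ and $w_j = (1+o(1)) s_i/h$. By \eqref{slow}, each of $h$, $(2M)^{2h^2}$ and $1/\eta$ is $O(\log\log n)$. By \eqref{slow} and \eqref{J-size}, we have $\eta(h_j) \leq \eta$ for all $j$ in $J(i-2) \cup J(i-1) \cup J(i)$.

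A \emph{candidate} is an ordered pair $(a,b)$ of admissible integers with $a+b=n$, and its \emph{weight} is $\rho(a)\rho(b)$. A candidate is \emph{balanced} if $i(a), i(b) \geq i-2$. It is \emph{ambiguous} if another candidate has the same ordered pair of labels.

\begin{proposition}[Weighted counts]\label{weights} The following hold for large $n$.
\begin{itemize}
\item[(i)] The balanced candidates have total weight $(c+o(1)) \log n$.
\item[(ii)] The candidates that are ambiguous or unbalanced have total weight $O(h^2 \eta \log n)$.
\item[(iii)] At most $2^{h^2}$ candidates have any given ordered pair of labels, and only $O(\log\log n)$ candidates have $\lambda(a) = \lambda(b)$.
\item[(iv)] For any label $\lambda$, the sum of $\rho(b)$ over the candidates $(a,b)$ with $\lambda(a) = \lambda$ is, after the omission of at most one term, at most
$$ \Delta \coloneqq \exp(-(\log n)^{9/10}).$$
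\end{itemize}
\end{proposition}

\begin{proof}
We build candidates one digit at a time, starting from the lowest. The digits $a_0,\dots,a_{j-1}$ determine $b_0,\dots,b_{j-1}$ and the carry $\kappa_j \in \{0,1\}$ into digit $j$, and then
\begin{equation}\label{digit}
a_j + b_j \equiv n_j - \kappa_j \pmod{Q_j}.
\end{equation}
Once the heights and the lower digits are fixed, the number of choices for $(a_j,b_j)$ is therefore at most
\begin{equation}\label{choices}
2M, \qquad (MQ_j)^{1/2}, \qquad \hbox{or} \qquad Q_j,
\end{equation}
according as $j$ is active for both, exactly one, or neither of $a$ and $b$. There is at most one choice if either digit is prescribed.

(i) Split the range $2^{s_{i-2}} \leq a \leq n - 2^{s_{i-2}}$ into $O(1)$ intervals on which $a$ and $b = n-a$ have constant heights $i_1$ and $i_2$. Put $f_j \coloneqq (Q_j/|X_j|) 1_{X_j}$. On one such interval the weight is
$$ (1+o(1)) \frac{c \log n}{\pi \sqrt{ab}} \Phi(a), \qquad \Phi(a) \coloneqq \prod_{j \in J(i_1)} f_j(a_j) \prod_{j \in J(i_2)} f_j(b_j),$$
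where pairs that are not candidates are given weight zero. The function $\Phi$ has period $L \coloneqq 2^{s_{i-4}}$. With the lower digits fixed, the factors with index $j$ have mean $1+O(\eta)$ over $a_j$ if $j \in J(i_1) \cap J(i_2)$, by \eqref{digit} and Theorem \ref{modular}(i). For every other $j$ they have mean exactly $1$. Averaging over the digits in decreasing order, we find that $\Phi$ has mean $1+O(h^2\eta) = 1+o(1)$ over a period.

Since $L = o(2^{s_{i-2}})$, the quantity $\sqrt{ab}$ varies by a factor $1+o(1)$ on each period. The $O(1)$ incomplete periods contribute $O(L 2^{-s_{i-2}} \log n) = o(1)$, with or without the factor $\Phi$. Finally $2^{s_{i-2}} = o(n)$, so the sum of $(ab)^{-1/2}$ over the whole range tends to $\int_0^1 (x(1-x))^{-1/2}\,dx = \pi$. This gives (i).

(ii) Suppose that $(a,b)$ and $(a',b')$ are distinct candidates with the same labels, and let $j$ be the least index with $a_j \neq a'_j$. The carries into digit $j$ agree, so $b_j \neq b'_j$ as well. Labels record the inactive digits, so $j$ is active for both $a$ and $b$, and $(a_j,b_j)$ is a twinned representation of $n_j - \kappa_j$ in $X_j$. Insert the indicator function of this last event into the calculation in (i). By Theorem \ref{modular}(ii), the mean at digit $j$ drops to at most $\eta$. There are at most $h^2$ possible $j$, so the balanced ambiguous candidates have weight $O(h^2\eta \log n)$.

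For the unbalanced candidates we may assume by symmetry that $i(a) = i_1 \leq i-3$. Then $b \geq n/2 \gg \prod_{j<i} Q_j$, and the first bound in \eqref{rho} gives
$$ \rho(b) \ll (\log n)^{1/2} \prod_{j<i:\ j \notin J(i(b))} Q_j^{-1/2}.$$
Fix both heights. Multiply this bound, the bound \eqref{rho} for $\rho(a)$, and the counts \eqref{choices} for $j \leq i_1$; the higher digits of $a$ vanish. The powers of $Q_j$ cancel for $j<i_1$. The index $i_1$ leaves a factor $Q_{i_1}^{1/2}$, and the indices $i-2$ and $i-1$ supply a factor $(Q_{i-2}Q_{i-1})^{-1/2}$. Summing over the $O(\log n)$ possible pairs of heights, we bound the total weight by
$$ O\left( (\log n)^2 (2M)^{2h^2} Q_{i-1}^{-1/2} \right),$$
which is less than $\eta$ for large $n$.

(iii) Fix both labels. If $j$ is active for both summands, there are at most two choices for $(a_j,b_j)$ by Theorem \ref{modular}(ii). Otherwise one of the two digits is prescribed. This gives the first claim.

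If $\lambda(a) = \lambda(b)$, then the common height is $i$ or $i-1$. Fix it, and let $j_0$ be the least active index. As $2a \equiv n \pmod{2^{s_{j_0}}}$, there are at most two choices for the digits below $j_0$. There are at most $2M$ choices at each active digit. The parts of $a$ and $b$ above the active digits are equal and have a known sum, so they are determined. The number of such candidates is thus at most $4(2M)^{h^2} \ll \log\log n$.

(iv) Let $i_1$ be the height recorded in $\lambda$, and consider the candidates with $\lambda(a) = \lambda$ and $i(b) = i_2$. There is a choice to be made at digit $j$ only when $j \in J(i_1)$ and $j \leq i_2$. By \eqref{rho} and \eqref{choices}, the sum of $\rho(b)$ over these candidates is
\begin{equation}\label{degree}
\ll (\log n)\, Q_{i_2}^{1/2} \prod_{j<i_2:\ j \notin J(i_1) \cup J(i_2)} Q_j^{-1/2}.
\end{equation}
If $i_2 \geq i-1$, the product includes the indices $i_2-3$, $i_2-2$ and $i_2-1$, so \eqref{degree} is at most $2^{-(1+o(1))w_i}$.

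Now suppose that $i_2 \leq i-2$, which forces $i_1 \geq i-1$. If $s_{i_2} \geq 10 w_{i_1}$, the product includes every $j$ with $s_j < 10w_{i_2}$, and these digits have total length at least $10w_{i_2}$. So \eqref{degree} is at most $2^{-4w_{i_2}} \log n$, where $w_{i_2} \geq s_{i_2}/h \gg (\log n)/h^2$. Summed over $i_2$, the cases considered so far contribute less than $\Delta$.

In the remaining case $s_{i_2} < 10w_{i_1}$, so that $b < 2^{s_{j_0}}$ with $j_0 \coloneqq \min J(i_1)$. The label $\lambda$ determines $a$, and hence $b$, modulo $2^{s_{j_0}}$. There is therefore at most one such candidate altogether, and this is the term that we omit.
\end{proof}

\subsection{Step 4: Counting the graphs}

Let $G_n$ be the simple graph whose edges are the sets $\{\lambda(a),\lambda(b)\}$, where $(a,b)$ is a candidate with $\lambda(a) \neq \lambda(b)$. An edge is \emph{regular} if it comes from a balanced unambiguous candidate, and \emph{irregular} otherwise. Let $N_n$ and $N'_n$ be the numbers of regular and irregular edges with both ends selected.

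A regular edge comes from exactly two candidates, $(a,b)$ and $(b,a)$. So Proposition \ref{weights} gives
\begin{equation}\label{r-decomp}
r_A(n) = 2N_n + O(2^{h^2} N'_n) + O(\log\log n)
\end{equation}
and
\begin{equation}\label{means}
\E N_n = \left(\frac{c}{2} + o(1)\right) \log n, \qquad \E N'_n \ll h^2 \eta \log n.
\end{equation}

\begin{proposition}[There are few graphs]\label{few}
As $n$ runs over the integers of a given large height $i$, the set of regular edges of $G_n$ takes at most $\exp(O(s_i/h))$ values.
\end{proposition}

\begin{proof}
The indices in the interval $J_0 \coloneqq J(i) \cap J(i-2)$ are active for both members of every balanced candidate. Record the following data about $n$:
\begin{itemize}
\item[(a)] the digits $n_j$ with $j \notin J_0$;
\item[(b)] for each $j \in J_0$ and $\kappa \in \{0,1\}$, the multiset of triples
$$ \left( \hbox{colour of } x,\ \hbox{colour of } y,\ \lfloor (x+y+\kappa)/Q_j \rfloor \right),$$
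where $(x,y)$ runs over the representations of $n_j - \kappa$ in $X_j$.
\end{itemize}

A balanced candidate is specified in three stages. First we choose the digits of $a$ below $J_0$; with (a), these determine the corresponding digits of $b$ and the carry into $J_0$. Next we choose a representation at each $j \in J_0$ in turn; here (b) lists the possible colour pairs and outgoing carries, with their multiplicities. Finally we choose the digits of $a$ above $J_0$; with (a) and the last carry, these determine the rest of $b$. The heights, admissibility and labels of $a$ and $b$ depend only on their digits outside $J_0$ and their colours inside $J_0$. So the data determine the multiset of label pairs of balanced candidates, and hence the regular edges.

The digits in (a) with $j \leq i$ have total length $O(w_i) = O(s_i/h)$. Each multiset in (b) has at most $2\mu_j$ members, so by Theorem \ref{modular}(iii) it takes at most
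$$ (2K_j^2+1)^{2\mu_j} \leq K_j^{8\mu_j} \leq Q_j^{8\eta}$$
values. Thus (b) takes at most $2^{16\eta s_i}$ values, and the claim follows since $\eta \leq 1/h$.
\end{proof}

\subsection{Step 5: Concentration}

We first show that the selected edges of $G_n$ nearly form a matching. Put $D \coloneqq \lceil (\log n)^{1/5} \rceil$. By Proposition \ref{weights}(iv), the neighbours of any vertex, with at most one exception, have total selection probability at most $\Delta$. Together with \eqref{means}, this shows that the expected number of selected stars with $j+1$ edges is $O(\Delta^j \log n)$, uniformly in $j \geq 1$.

Apply Markov's inequality to the stars with $D+1$ edges. Then apply \eqref{disjoint}, with $x=2D$ and $j=D$, to the vertex sets of paths with two edges. We find that with probability $1-O(n^{-2})$ the selected subgraph has maximum degree at most $D$ and has fewer than $2D$ disjoint paths with two edges. Removing the edges that meet a maximal family of such paths shows that
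\begin{equation}\label{matching}
\hbox{all but at most $6D^2$ of the selected edges of $G_n$ form a matching.}
\end{equation}

Next apply \eqref{disjoint} to the irregular edges, with $x \coloneqq 2^{-h^2} h^{-1} \log n$ and $j \coloneqq \lfloor x/2 \rfloor$. By \eqref{means} and the definition of $\eta$, the probability that at least $x$ disjoint irregular edges are selected is at most
$$ \left( O(h^3 2^{h^2} \eta) \right)^{\lfloor x/2 \rfloor} = \exp\left( -(1+o(1)) \frac{2^{h^2}}{2h} \log n \right) \leq n^{-2}.$$
By the Borel--Cantelli lemma, almost surely every large $n$ satisfies both \eqref{matching} and
\begin{equation}\label{irregular}
2^{h^2} N'_n \leq 2^{h^2} (x + 6D^2) = o(\log n).
\end{equation}

It remains to treat the regular edges. Let $N_n^*$ be the size of the largest matching of selected regular edges, and put $t \coloneqq s_i h^{-1/3}$. By Proposition \ref{weights}(iv), the quantity $\Sigma$ in \eqref{janson} is at most $(1+2(1+\Delta)) \E N_n \leq 5\,\E N_n$. Using \eqref{janson}, and \eqref{disjoint} with $x = \E N_n + t$ and $j = \lfloor t/2 \rfloor$, we obtain
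$$ \P\left( N_n \leq \E N_n - t \ \hbox{ or } \ N_n^* \geq \E N_n + t \right) \leq 2\exp(-c' s_i h^{-2/3})$$
for some $c'>0$ depending only on $c$.

The event here depends on $n$ only through its height and its set of regular edges. By Proposition \ref{few}, the probability that it occurs for \emph{some} $n$ of height $i$ is at most
$$ 2\exp\left( O(s_i/h_i) - c' s_i h_i^{-2/3} \right).$$
This is summable in $i$, since $h_i \to \infty$, $h_i \leq \log s_i$ and $s_i \geq i$. By the Borel--Cantelli lemma and \eqref{matching}, almost surely
$$ \E N_n - t \leq N_n \leq N_n^* + 6D^2 \leq \E N_n + t + 6D^2$$
for all large $n$. As $t + 6D^2 = o(\log n)$, Theorem \ref{main} now follows from \eqref{r-decomp}, \eqref{means} and \eqref{irregular}.

\section{A two-dimensional construction}\label{2d-sec}

We now prove Theorem \ref{modular}.

\subsection{Step 1: Reduction to the plane}

It is enough to work in $\F_p^2$, and we can allow a small exceptional set there.

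\begin{proposition}[Coloured parabolae]\label{plane}
Let $k \geq 16$ be a fourth power. There is a reduced residue class, depending only on $k$, such that the following holds for all sufficiently large primes $p$ in the class. There are sets $Y, E \subset \F_p^2$ with $|E| = O_k(p)$, and a colouring of $Y$ with $O_k(p^{k^{-9/4}})$ colours, such that:
\begin{itemize}
\item[(i)] every $z \in \F_p^2$ has at most $2k^2$ representations in $Y$, no three of which have the same colour pair;
\item[(ii)] every $z \notin E$ has $k^2 + O(k^{3/2})$ representations in $Y$, at most $6k^{7/4}$ of which are twinned.
\end{itemize}
\end{proposition}

Let us deduce Theorem \ref{modular}. Let $g$ be a power of two that is large in terms of $\eta$, put $k \coloneqq g^{24}$, and write $Q = B^2$, where $B$ is large in terms of $g$. By the prime number theorem in arithmetic progressions, Proposition \ref{plane} applies to some prime $p \in [B/2g^2, B/g^2]$.

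Identify $x \in \{0,\dots,Q-1\}$ with the point $(x_1,x_2) \in \{0,\dots,B-1\}^2$ for which $x = x_1 + Bx_2$. Cut the range of $x_2$ into $g$ equal intervals, which we call strips, and let $\iota(x) \in \{1,\dots,g\}$ be the index of the strip of $x$. Choose $\tau_1,\dots,\tau_g \in \F_p^2$ uniformly and independently, and set
$$ \bar x \coloneqq ((x_1,x_2) \bmod p) - \tau_{\iota(x)}, \qquad X \coloneqq \{ x : \bar x \in Y \}.$$
Colour $x \in X$ by $\iota(x)$, $\lfloor x_1/p \rfloor$, $\lfloor x_2/p \rfloor$ and the colour of $\bar x$. This uses a palette of $K = O_g(p^{k^{-9/4}})$ colours.

Fix $n \in \Z/Q\Z$ and write $y \coloneqq n-x \bmod Q$. The integer $x_1+y_1$ takes at most two values, which differ by $B$, and each is taken on an interval of $x_1$. Once this value is fixed, $y_2$ is a reflection of $x_2$ modulo $B$, and a reflected strip meets at most two strips. So classifying $x$ according to $x_1+y_1$, $\iota(x)$ and $\iota(y)$ divides the square into at most $4g$ rectangles, each of area at most $B^2/g$. A given strip occurs as $\iota(x)$ for at most four rectangles, and as $\iota(y)$ for at most four.

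On each rectangle $(x_1+y_1,x_2+y_2)$ is constant, and hence so is $z \coloneqq \bar x + \bar y$. Call the rectangle \emph{bad} if $z \in E$. As $z$ is uniformly distributed, this has probability $O_g(1/p)$. Among any $33$ rectangles there are three that involve pairwise disjoint sets of strips, and these three are bad independently. There are only $O_g(p^2)$ choices of $n$ and of three rectangles. We may therefore fix $\tau_1,\dots,\tau_g$ so that every $n$ has at most $32$ bad rectangles.

In a rectangle of area $S$, each representation of $z$ in $Y$ lifts to $S/p^2 + O(B/p)$ representations of $n$ in $X$. The bad rectangles have total area $O(B^2/g)$, and $gp/B \leq 1/g$. Summing over the rectangles gives
$$ r_X(n) = \left(1 + O\left(\frac{1}{g}\right)\right) \frac{k^2B^2}{p^2}.$$
The same estimate holds for $\mu$, which is the mean of $r_X$. For large $g$ this gives (i) and the bounds $1 \leq \mu \leq 5k^2g^4$. It follows that
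$$ K^\mu = O_g\left(p^{5g^4k^{-1/4}}\right) = O_g\left(p^{5/g^2}\right),$$
which gives (iii).

For (ii), consider two representations of $n$ with the same colour pair. Their values of $x_1+y_1$ differ by less than $2p < B$, and so coincide. They thus lie in the same rectangle, and reduce to representations of the same $z$ with the same colour pair. The reductions are distinct, because $x$ is determined by $\bar x$ and the colour of $x$. Hence no colour pair occurs three times, and twinned representations reduce to twinned representations. Summing over the rectangles as before, the number of twinned representations of $n$ is $O((k^{-1/4} + g^{-1})\mu)$. This is at most $\eta\mu$ for large $g$, which completes the deduction.

\subsection{Step 2: The parabolae}

We turn to Proposition \ref{plane}. Choose distinct primes $q_1,\dots,q_k > k$ and a positive integer $u_0$ with $u_0 + j \equiv q_j \pmod{q_j^2}$ for each $j$. Put
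$$ U \coloneqq \{u_0+1,\dots,u_0+k\}, \qquad \Lambda \coloneqq \prod_{u \in U} u.$$
The prime $q_j$ divides $u_0+j$ exactly once and divides no other element of $U$. So $-1$ and the elements of $U$ are multiplicatively independent modulo squares.

For independent uniform signs $\eps_u \in \{-1,1\}$, $u \in U$, each sum $\sum_{u+v=s} \eps_u\eps_v$ has second moment at most $2k$. We can therefore fix signs with
\begin{equation}\label{signs}
\sum_{s \in U+U} \left| \sum_{u,v \in U:\ u+v=s} \eps_u \eps_v \right| \leq 3k^{3/2}.
\end{equation}
By quadratic reciprocity and the independence just noted, there is a reduced residue class modulo $8\Lambda$ such that, for every prime in the class, the Legendre symbol $\chi$ satisfies
$$ \chi(-1) = -1, \qquad \chi(u) = \eps_u \quad (u \in U).$$
Let $p$ be a large prime in this class, and define
$$ Y \coloneqq \{ (u\xi, u\xi^2) : u \in U,\ \xi \in \F_p \backslash \{0\} \}.$$
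Each point of $Y$ determines its parameters $u$ and $\xi$.

A representation of $z = (a,b)$ is a solution of
$$ u\xi + v\zeta = a, \qquad u\xi^2 + v\zeta^2 = b$$
with $u,v \in U$ and $\xi,\zeta \neq 0$. Put $s \coloneqq u+v$. The first equation is parametrized by $\xi = a/s + v\tau$ and $\zeta = a/s - u\tau$, and the second then reads
\begin{equation}\label{quadratic}
uv\tau^2 = D_s, \qquad D_s \coloneqq \frac{sb-a^2}{s^2}.
\end{equation}
So each pair $(u,v)$ gives at most two representations. The colour of $(u\xi,u\xi^2)$ will include $u$, so this proves Proposition \ref{plane}(i).

Let $E_0$ consist of those $(a,b)$ with $a=0$, or with $a^2 = sb$ for some $s \in U \cup (U+U)$. Then $|E_0| = O_k(p)$. For $z \notin E_0$ every $D_s$ is non-zero, and every solution of \eqref{quadratic} has $\xi,\zeta \neq 0$. By \eqref{signs},
\begin{equation}\label{flat}
r_Y(z) = \sum_{u,v \in U} \left(1 + \eps_u\eps_v \chi(D_{u+v})\right) = k^2 + O(k^{3/2}).
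\end{equation}

The roots belonging to different pairs with the same sum $s$ are linearly related. To express this, choose complex square roots $t_u \coloneqq \sqrt{\eps_u u}$, and let $R$ be the ring that they generate. Since the $\eps_u u$ are independent modulo squares, $R$ is an order in a number field of degree $r \coloneqq 2^k$, and is isomorphic to $\Z[T_u : u \in U]/(T_u^2 - \eps_u u : u \in U)$. Each $\eps_u u$ is a square modulo $p$, so there is a ring homomorphism $\phi \colon R \to \F_p$. We use $\phi$ to let $R$ act on $\F_p$. The elements
$$ \beta_{uv} \coloneqq \Lambda t_v/t_u $$
lie in $R$ and satisfy
\begin{equation}\label{beta}
\beta_{uv}\beta_{vu} = \Lambda^2, \qquad \beta_{uv}^2 = \eps_u\eps_v \Lambda^2 v/u.
\end{equation}
For $z \notin E_0$ and $s \in U+U$, fix $\delta_s = \delta_s(z) \in \F_p$ with
\begin{equation}\label{delta}
\Lambda^2 \delta_s^2 = \chi(D_s) D_s;
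\end{equation}
this is possible because $\chi(-1)=-1$. If \eqref{quadratic} is solvable, then $\eps_u\eps_v = \chi(D_s)$, so $(v\tau)^2 = \beta_{uv}^2\delta_s^2$. The two values of $\xi$ are then
\begin{equation}\label{roots}
\xi = \frac{a}{s} \pm \beta_{uv} \delta_s.
\end{equation}

\subsection{Step 3: The colouring}

Put $m \coloneqq k^{3/4}$ and $d \coloneqq m^2$. Choose a prime $\ell$ in the same residue class as $p$ with
$$ p^{1/m^3} \leq \ell \leq 2p^{1/m^3}.$$
As before, there is a ring homomorphism $\psi \colon R \to \F_\ell$. For $\omega \in R$, let $\|\omega\|$ be the largest absolute value of a conjugate of $\omega$. This is submultiplicative, and extends to a norm on $R \otimes \R$. Put $H \coloneqq p^{1/r}$ and
$$ Z \coloneqq \{ \phi(\omega) : \omega \in \ker \psi,\ \|\omega\| \leq H/10 \}.$$
We will see in Step 4 that $Z$ has density $O_k(1/\ell)$ in $\F_p$. The point of the next proposition is that $m$ coincidences of colour force $m^2$ memberships in $Z$.

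\begin{proposition}[Separating the roots]\label{colouring}
For any $\alpha_1,\dots,\alpha_d \in \F_p$ there is a colouring $\gamma$ of $\F_p$ with $O_k(\ell)$ colours that has the following property. If $\theta,\delta \in \F_p$ and
\begin{equation}\label{same}
\gamma(\theta + \beta_{uv}\delta) = \gamma(\theta - \beta_{uv}\delta)
\end{equation}
for $m$ different pairs $(u,v) \in U^2$ with the same sum, then $\alpha_j \delta \in Z$ for all $1 \leq j \leq d$.
\end{proposition}

\begin{proof}
By Lemma \ref{lattice}, non-zero elements of $\ker\phi$ have norm at least $H$, and $\ker \phi$ has a convex fundamental domain $\mathcal{D} \subset R \otimes \R$ of diameter $O_k(H)$. For $x \in \F_p$, let $[x]$ be the unique element of $R \cap \mathcal{D}$ with $\phi([x]) = x$. Let $C \coloneqq \max_{u,v} \|\beta_{uv}\| \geq 1$, and partition $\mathcal{D}$ into $O_k(1)$ cells of diameter at most $H/(10C^2)$. Let $F \colon \F_\ell^d \to \F_\ell$ be the function from Lemma \ref{norm}. The colour $\gamma(\xi)$ consists of
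\begin{itemize}
\item the cells containing $[\alpha_j\xi]$ and $[\alpha_j\xi/(2\Lambda^2)]$, for $1 \leq j \leq d$;
\item the value $F(\psi([\alpha_1\xi]),\dots,\psi([\alpha_d\xi]))$.
\end{itemize}

Suppose that $(u,v)$ satisfies \eqref{same}. Fix $j$, and write $x_\pm \coloneqq \alpha_j(\theta \pm \beta_{uv}\delta)$. The element
$$ \omega_j \coloneqq \beta_{vu} \left( [x_+/(2\Lambda^2)] - [x_-/(2\Lambda^2)] \right) \in R$$
has $\|\omega_j\| \leq H/(10C)$, and $\phi(\omega_j) = \alpha_j\delta$ by \eqref{beta}. At most one element of $R$ has these two properties, so $\omega_j$ does not depend on $(u,v)$.

Next, $[x_+] - [x_-] - 2\beta_{uv}\omega_j$ lies in $\ker\phi$ and has norm at most $H/10 + H/5$, so it vanishes. Thus $[x_+] - \beta_{uv}\omega_j$ is the midpoint of $[x_+]$ and $[x_-]$. It lies in $R$, lies in $\mathcal{D}$ by convexity, and is mapped by $\phi$ to $\alpha_j\theta$. It is therefore equal to $[\alpha_j\theta]$, and we have the exact identities
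$$ [\alpha_j(\theta \pm \beta_{uv}\delta)] = [\alpha_j\theta] \pm \beta_{uv}\omega_j$$
in $R$. Apply $\psi$, and put $x \coloneqq (\psi([\alpha_j\theta]))_{j=1}^d$ and $y \coloneqq (\psi(\omega_j))_{j=1}^d$. The last component of \eqref{same} becomes
$$ F(x + \psi(\beta_{uv})y) = F(x - \psi(\beta_{uv})y).$$

The $m$ given pairs have the same sum, so their ratios $v/u$ are distinct positive rationals. By \eqref{beta}, the elements $\psi(\beta_{uv})^2$ are then distinct and non-zero when $\ell$ is large. Lemma \ref{norm} gives $y=0$. Hence each $\omega_j$ lies in $\ker\psi$, and $\alpha_j\delta = \phi(\omega_j) \in Z$.
\end{proof}

Give the point $(u\xi,u\xi^2) \in Y$ the colour $(u,\gamma(\xi))$. As $m^3 = k^{9/4}$, this uses $O_k(p^{k^{-9/4}})$ colours. For $z \notin E_0$, call a sum $s \in U+U$ \emph{degenerate} if $\alpha_j\delta_s(z) \in Z$ for all $j$. Let $E$ consist of $E_0$ and of all $z \notin E_0$ with at least $m$ degenerate sums.

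Let $z \notin E$. A representation of $z$ is twinned only if the two roots \eqref{roots} belonging to its pair $(u,v)$ have the same colour. By Proposition \ref{colouring}, this happens for fewer than $m$ pairs with any given non-degenerate sum, and there are fewer than $2k$ sums. The degenerate sums account for fewer than $mk$ further pairs. So $z$ has at most $6mk = 6k^{7/4}$ twinned representations. With \eqref{flat}, this proves Proposition \ref{plane}(ii).

\subsection{Step 4: Bounding the exceptional set}

It remains to choose $\alpha_1,\dots,\alpha_d$ so that $|E| = O_k(p)$. We choose them uniformly and independently. As in \cite{tao}, averaging over the random parameters removes the need for estimates of Lang--Weil type.

We first majorize $1_Z$ by a function with a bounded Fourier $L^1$ norm. Define $Z'$ in the same way as $Z$, but with $H/5$ in place of $H/10$. The map $\phi$ is injective on the elements of $R$ of norm at most $H/5$. Distinct points of $\ker\psi$ are at distance at least $\ell^{1/r}$ by Lemma \ref{lattice}, so a volume comparison gives $|Z'| \ll_k p/\ell$. The ball of radius $H/5$ can be covered by $O_k(1)$ balls of radius $H/20$, and by taking differences we see that each of these contains at most $|Z|$ points of $\ker\psi$. Hence $|Z'| \ll_k |Z|$. Now set
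$$ f(x) \coloneqq \frac{1}{|Z|} \sum_{y \in Z} 1_{Z'}(x-y) = \sum_{\nu \in \F_p} \hat f(\nu) e^{2\pi i \nu x/p}.$$
Since $Z - Z \subset Z'$, we have $f \geq 1_Z$. Moreover
\begin{equation}\label{fourier}
\hat f(0) = \frac{|Z'|}{p} \ll_k \frac{1}{\ell}, \qquad \sum_{\nu} |\hat f(\nu)| \leq \left( \frac{|Z'|}{|Z|} \right)^{1/2} \ll_k 1,
\end{equation}
where the second estimate uses the Cauchy--Schwarz inequality and Parseval's identity.

Fix a set $S \subset U+U$ of size $m$. For $z \notin E_0$, let $P(z)$ be the probability that a uniformly random $\alpha \in \F_p$ has $\alpha\delta_s(z) \in Z$ for all $s \in S$. All the sums in $S$ are then degenerate with probability $P(z)^d$. By orthogonality,
$$ P(z) \leq \E_\alpha \prod_{s \in S} f(\alpha\delta_s(z)) \leq \hat f(0)^m + T(z),$$
where $T(z)$ is the sum of $\prod_{s \in S} |\hat f(\nu_s)|$ over the non-zero vectors $(\nu_s) \in \F_p^S$ with
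\begin{equation}\label{relation}
\sum_{s \in S} \nu_s \delta_s(z) = 0.
\end{equation}
Considering which of the two terms is larger, and using $P(z) \leq 1$ and $\ell^{md} \geq p$, we obtain
\begin{equation}\label{Pd}
P(z)^d \leq \left(2\hat f(0)^m\right)^d + 2T(z) \ll_k \frac{1}{p} + T(z).
\end{equation}

We claim that a given non-zero vector $(\nu_s)$ satisfies \eqref{relation} for only $O_k(p)$ points $z = (a,b) \notin E_0$. Fix $a \neq 0$ and the signs $\chi(D_s)$, $s \in S$. By \eqref{delta} we have $\delta_s^2 = L_s(b)$, where the $L_s$ are polynomials of degree one with the distinct roots $a^2/s$. No non-empty product of distinct $L_s$ is a square, so by Kummer theory the $\sqrt{L_s}$ are linearly independent over the field of rational functions. The product
$$ \prod_{(e_s) \in \{-1,1\}^S} \ \sum_{s \in S} e_s \nu_s \sqrt{L_s}$$
is therefore non-zero. It is a polynomial expression in the $L_s$, of degree at most $2^m$, and it vanishes at $b$ whenever \eqref{relation} holds. This leaves $O_k(1)$ values of $b$, which proves the claim.

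The claim and \eqref{fourier} give $\sum_{z \notin E_0} T(z) \ll_k p$. Summing \eqref{Pd} over $z$, and then over the $O_k(1)$ sets $S$, we conclude that $\E|E| \ll_k p$. Some choice of $\alpha_1,\dots,\alpha_d$ therefore has $|E| = O_k(p)$. This proves Proposition \ref{plane}, and with it Theorems \ref{modular} and \ref{main}.

\begin{remark}
The error term $o(1)$ that this argument gives in Theorem \ref{main} decays extremely slowly, because of the conditions \eqref{slow} and the dependence of the constants on $k$. The lower bounds in \cite{es1} and \cite{horvath} only show that it cannot be $o((\log n)^{-1/2})$. We do not know the best possible rate.
\end{remark}

\appendix

\section{Two algebraic lemmas}

The first lemma is the norm form construction attributed to \cite{shi} in the introduction.

\begin{lemma}\label{norm}
Let $\ell$ be an odd prime and let $m \geq 1$. There is a function $F \colon \F_\ell^{m^2} \to \F_\ell$ with the following property. If $b_1,\dots,b_m \in \F_\ell$ have distinct non-zero squares, and $F(x+b_jy) = F(x-b_jy)$ for all $1 \leq j \leq m$, then $y=0$.
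\end{lemma}

\begin{proof}
Since $1+3+\dots+(2m-1) = m^2$, we may identify the vector space $\F_\ell^{m^2}$ with $\prod_{e=1}^m \F_{\ell^{2e-1}}$. Let $\mathcal{N}_e$ be the norm from $\F_{\ell^{2e-1}}$ to $\F_\ell$. It is a form of degree $2e-1$ that vanishes only at zero. Put $F(x) \coloneqq \sum_{e=1}^m \mathcal{N}_e(x_e)$.

The polynomial $F(x+Ty) - F(x-Ty) \in \F_\ell[T]$ has degree at most $2m-1$ and has the $2m$ distinct roots $\pm b_j$, so it is zero. Suppose that $y \neq 0$, and let $e$ be the largest index with $y_e \neq 0$. The terms with larger index cancel, and those with smaller index have degree less than $2e-1$. The coefficient of $T^{2e-1}$ is thus $2\mathcal{N}_e(y_e) \neq 0$, a contradiction.
\end{proof}

The second lemma records standard facts about ideal lattices. As in Section \ref{2d-sec}, $\|\omega\|$ is the largest absolute value of a conjugate of $\omega$.

\begin{lemma}\label{lattice}
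Let $R$ be an order in a number field of degree $r$, and let $I$ be an ideal of finite index $q$ in $R$. Then every non-zero $\omega \in I$ has $\|\omega\| \geq q^{1/r}$. Moreover, there is a convex subset of $R \otimes \R$, of diameter $O_R(q^{1/r})$, that meets each coset of $I$ exactly once.
\end{lemma}

\begin{proof}
If $\omega \in I$ is non-zero, then $\omega R \subset I$. The index of $\omega R$ in $R$ is the absolute value of the field norm of $\omega$, so $q \leq \|\omega\|^r$.

Fix a $\Z$-basis $e_1,\dots,e_r$ of $R$. There are more than $q$ combinations of the $e_j$ with coefficients in $\{0,\dots,\lfloor q^{1/r} \rfloor\}$, so two of them differ by a non-zero $\omega \in I$. The vectors $v_j \coloneqq \omega e_j$ lie in $I$, are linearly independent, and have norm $O_R(q^{1/r})$.

For each $j$, among the elements of $I$ in the real span of $v_1,\dots,v_j$, choose one whose coefficient of $v_j$ is positive and minimal, and reduce its other coefficients modulo $1$. The resulting vectors form a basis of $I$, and all their coefficients lie in $[0,1]$. The half-open parallelepiped that they span has the required properties.
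\end{proof}

\end{document}
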